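\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}

\begin{document}

\title{eigenstate thermalization for free sums of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the eigenstate thermalization hypothesis in the bulk of the spectrum of $A+UBU^{*}$, where $A$ and $B$ are deterministic Hermitian $N\times N$ matrices and $U$ is a Haar unitary. Between bulk eigenvectors, a bounded deterministic observable agrees with an explicit diagonal matrix up to an entrywise error of order $\sqrt{\log N/N}$. A corresponding estimate holds in operator norm on energy shells of any width above $\log N/N$. The order of the error is optimal, logarithm included. The proof uses no local law. It rests on an entropy inequality whose stability constant is the denominator in the two-variable Cauchy transform of a bi-free convolution.
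\end{abstract}


\maketitle

\section{introduction}

This paper proves the eigenstate thermalization hypothesis, with the optimal error term, for the basic random matrix model of free convolution. It also shows that this property is governed by a function of two complex variables which also appears in bi-free harmonic analysis.

Let $A$ and $B$ be deterministic Hermitian $N\times N$ matrices with empirical spectral laws $\mu_A$ and $\mu_B$, and let $U$ be Haar distributed on the unitary group. The eigenvalues $\lambda_1,\dots,\lambda_N$ of
\begin{equation}\label{eq:model}
H=A+UBU^{*}
\end{equation}
are described by the free convolution $\mu_A\boxplus\mu_B$. The \emph{eigenstate thermalization hypothesis} of Deutsch \cite{De} and Srednicki \cite{Sr} concerns the orthonormal eigenvectors $u_1,\dots,u_N$. It asserts that a deterministic matrix $M$ of norm one satisfies
\begin{equation}\label{eq:eth}
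\langle u_i,Mu_j\rangle=\delta_{ij}\,\langle M\rangle_{\lambda_i}+O(N^{-1/2}),
\end{equation}
up to a slowly growing factor in the error, where $\langle M\rangle_E$ is a smooth deterministic function of the energy $E$. For $i=j$ this is a quantitative form of quantum unique ergodicity. In the model \eqref{eq:model}, Biane's subordination theorem \cite{Bi} suggests the value
\begin{equation}\label{eq:thermal}
\langle M\rangle_E=\frac{\Tr\left(M\,|\omega_1(E)-A|^{-2}\right)}{\Tr|\omega_1(E)-A|^{-2}},
\end{equation}
where $\omega_1$ is the subordination function attached to $A$.

For matrices with independent entries the hypothesis is well understood. Bourgade and Yau \cite{BY} obtained quantum unique ergodicity for generalized Wigner matrices. Cipolloni, Erd\H{o}s and Schr\"{o}der proved \eqref{eq:eth} for Wigner matrices with the error $N^{-1/2+\varepsilon}$ \cite{CES}, and later with the correct dependence on the Hilbert--Schmidt norm of $M$ \cite{CES2}. The error $N^{-1/2+\varepsilon}$ was then reached in the bulk for deformed Wigner matrices \cite{CEHK} and for Wigner-type matrices \cite{ER}. (See also \cite{BES21} for the equipartition of energy between two Wigner summands and \cite{BL} for delocalization with the sharp logarithm.)

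Less is known for \eqref{eq:model}, whose entries are not independent. Following Kargin \cite{Ka}, Bao, Erd\H{o}s and Schnelli \cite{BES17} proved a local law on the optimal scale. They deduced that the bulk eigenvectors have coordinates of size at most $N^{-1/2+\varepsilon}$ in the eigenbasis of $A$. Che and Landon \cite{CL} proved the universality of the local eigenvalue statistics. A local law for one resolvent determines averages of $\langle u_i,Mu_i\rangle$ over many consecutive indices, but it does not determine a single term. To our knowledge, \eqref{eq:eth} has remained open for general $A$ and $B$, even with an error $o(1)$.

Our problem is related to the work of Huang and Wang \cite{HW}. They studied Voiculescu's bi-free partial $R$-transform \cite{V} through the function theory of the two-variable Cauchy transform of a planar measure, in place of the combinatorics of cumulants. The problem \eqref{eq:eth} is about such a measure. Indeed, the squared moduli of its left side are the weights in the joint spectral measure, at the vector $M$, of left and right multiplication by $H$. In the free limit this commuting pair is a sum of two bi-free pairs, and the Cauchy transform of its law has an explicit denominator $\Delta(z,w)$. We show that a lower bound for $|\Delta|$ controls the eigenvectors at finite $N$. This one estimate takes the place of the expansions for products of resolvents used in \cite{CES,CES2,CEHK,ER}.

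The paper is arranged as follows. Section 2 introduces $\Delta$ and bounds it from below in the bulk. Section 3 estimates two integrals over the unitary group and proves an entropy inequality in which $\Delta$ appears as the stability constant. Together these bound the expected volume of the approximate eigenvectors which violate \eqref{eq:eth}. In Section 4 we show that a single bad pair of eigenvectors would produce too large a volume. The outcome is Theorem \ref{thm:main}, an operator norm estimate on all energy shells of width at least $\log N/N$, under the same assumptions as the local law in \cite{BES17}. It gives \eqref{eq:eth} in the bulk with the error $\sqrt{\log N/N}$, as well as delocalization in every direction with the sharp logarithm. Two examples show that the error cannot be improved and that thermalization can fail when $\Delta$ vanishes. Measuring the set of approximate eigenvectors by its entropy is an idea we know from the work of Backhausz and Szegedy \cite{BS} on random regular graphs. Other borrowed devices are credited where they are used.

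\section{subordination and the two-variable Cauchy transform}

\subsection{Subordination}

We write $\Tr$ for the usual trace and put $\tr=N^{-1}\Tr$ on $N\times N$ matrices. The operator norm is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|X\|_2=(\Tr X^{*}X)^{1/2}$, and $\langle x,y\rangle=x^{*}y$.

The following assumptions are in force throughout. The matrices $A=A_N$ and $B=B_N$ are bounded in norm uniformly in $N$, and $\mu_A$ and $\mu_B$ converge weakly to $\mu_1$ and $\mu_2$. Neither limit is a point mass, and at least one of them has three or more points in its support. The \emph{bulk} is the open set on which $\mu_1\boxplus\mu_2$ has a strictly positive real-analytic density. We fix a compact interval $I$ in the bulk and put
\[
\Omega=\{E+i\eta:E\in I,\ 0<\eta\leq1\}.
\]
The positive constants $c$ and $C$ may change from line to line. They depend only on $I$ and on the two sequences of matrices. The size $N$ is always assumed large.

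Let $G$ be the Cauchy transform of $\mu_A\boxplus\mu_B$, and let $F=1/G$. By \cite{Bi,BB}, there are analytic self-maps $\omega_1,\omega_2$ of the upper half-plane such that
\begin{equation}\label{eq:sub}
\tr(\omega_1(z)-A)^{-1}=\tr(\omega_2(z)-B)^{-1}=G(z),\qquad \omega_1(z)+\omega_2(z)=z+F(z).
\end{equation}
We extend them to the lower half-plane by reflection. These functions depend on $N$. It is proved in \cite[Section 5]{BES16} (see also \cite[Section 3]{BES17}) that, under our assumptions,
\begin{equation}\label{eq:bulk}
|\omega_j(z)|\leq C,\qquad \Im\omega_j(z)\geq c,\qquad z\in\Omega,\quad j=1,2.
\end{equation}
This deterministic statement is the only result we take from those papers. By \eqref{eq:sub}, it implies that $c\leq-\Im G\leq|G|\leq C$ on $\Omega$.

The normal matrices
\[
a(z)=F(z)(\omega_1(z)-A)^{-1}-1,\qquad b(z)=F(z)(\omega_2(z)-B)^{-1}-1
\]
have trace zero, and their norms are bounded on $\Omega$. We put
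\[
D(z)=\det\left(1-Ub(z)U^{*}a(z)\right).
\]
The factorization in the next lemma is a standard one in free probability; compare \cite{Le}.

\begin{lem}\label{lem:factor}
For $z\in\Omega$ we have
\begin{equation}\label{eq:factor}
1-Ub(z)U^{*}a(z)=F(z)\,(\omega_2(z)-UBU^{*})^{-1}(z-H)(\omega_1(z)-A)^{-1}.
\end{equation}
If moreover $\eta=\Im z\leq1/2$, then
\begin{equation}\label{eq:density}
\eta^{2}\|(z-H)^{-1}\|_2^{2}\leq\log\left|\frac{D(z+i\eta)}{D(z)}\right|^{2}+CN\eta.
\end{equation}
\end{lem}

\begin{proof}
Write $x=\omega_1(z)-A$ and $y=\omega_2(z)-UBU^{*}$. Then
\[
y\left(1-UbU^{*}a\right)x=yx-(F-y)(F-x)=F(x+y-F)=F(z-H),
\]
which is \eqref{eq:factor}. Hence $D(z)/\det(z-H)$ is a deterministic function, with logarithmic derivative $NG(F'-\omega_1'-\omega_2')=-NG$. The logarithm of its modulus therefore changes by at most $CN\eta$ between $z$ and $z+i\eta$. Finally,
\[
\log\left|\frac{\det(z+i\eta-H)}{\det(z-H)}\right|^{2}=\sum_{i}\log\left(1+\frac{3\eta^{2}}{|z-\lambda_i|^{2}}\right)\geq\sum_i\frac{\eta^{2}}{|z-\lambda_i|^{2}},
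\]
because $\log(1+3s)\geq s$ for $0\leq s\leq1$.
\end{proof}

\subsection{The denominator of the bi-free convolution}

The two-variable Cauchy transform of a probability measure $\nu$ on $\mathbb{R}^{2}$ is
\[
G_\nu(z,w)=\int\frac{d\nu(s,t)}{(z-s)(w-t)}.
\]
In \cite[(2.3)]{HW} the partial $R$-transform is written as $1-1/h_\nu$ plus two terms which involve only the marginals. Here $h_\nu$ is $G_\nu$ divided by the two marginal Cauchy transforms, with the values of these transforms taken as coordinates. Thus $1-1/h_\nu$ is additive under bi-free convolution.

We apply this to the images $\nu_A$, $\nu_B$ and $\nu$ of $\mu_A$, $\mu_B$ and $\mu_A\boxplus\mu_B$ under the map $t\mapsto(t,t)$. These are the joint laws of left and right multiplication, and $\nu$ is the bi-free convolution of $\nu_A$ and $\nu_B$. Put
\[
k_A(z,w)=\tr a(z)a(w),\qquad k_B(z,w)=\tr b(z)b(w),\qquad \Delta=1-k_Ak_B.
\]
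At the point $(G(z),G(w))$ we have $h_{\nu_A}=1+k_A$ and $h_{\nu_B}=1+k_B$. The additivity then reads
\begin{equation}\label{eq:bifree}
G_\nu(z,w)=G(z)G(w)\,\frac{(1+k_A(z,w))(1+k_B(z,w))}{\Delta(z,w)},
\end{equation}
a special case of the subordination formula in \cite{BBGS}.

The identities behind \eqref{eq:bifree} are elementary. By the resolvent identity,
\[
(1+k_A(z,w))(\omega_1(z)-\omega_1(w))=F(z)-F(w),
\]
and similarly for $B$. Together with \eqref{eq:sub}, this gives
\begin{equation}\label{eq:system}
\begin{cases}
\omega_2(z)-\omega_2(w)=z-w+k_A(z,w)(\omega_1(z)-\omega_1(w));\\
\omega_1(z)-\omega_1(w)=z-w+k_B(z,w)(\omega_2(z)-\omega_2(w)).
\end{cases}
\end{equation}
Taking $w=\overline{z}$ and $\eta=\Im z$, we find that
\begin{equation}\label{eq:norms}
\tr a(z)^{*}a(z)=\frac{\Im\omega_2(z)-\eta}{\Im\omega_1(z)},\qquad
\tr b(z)^{*}b(z)=\frac{\Im\omega_1(z)-\eta}{\Im\omega_2(z)}.
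\end{equation}

\begin{prop}\label{prop:delta}
For $z,w\in\Omega$ we have
\[
0\leq\Delta(z,\overline{z})\leq C\,\Im z,\qquad |\Delta(z,w)|\geq c,\qquad |\omega_1(z)-\omega_1(w)|\leq C|z-w|.
\]
\end{prop}

\begin{proof}
By \eqref{eq:norms}, $1-\Delta(z,\overline{z})$ is the product of the two nonnegative numbers $1-\eta/\Im\omega_j(z)$. So the first statement follows from \eqref{eq:bulk}.

Suppose the second statement fails. Then $\Delta(z_N,w_N)\to0$ for some $z_N,w_N\in\Omega$, along a subsequence of sizes $N\to\infty$. By \eqref{eq:bulk}, we may assume that the values of $\omega_1$ and $\omega_2$ at these points converge in the open upper half-plane, and that the values of $F$ converge to nonzero limits. The matrices $a(z_N)$, $a(w_N)$, $b(z_N)$, $b(w_N)$ then give rise to four limiting functions $f_1,f_1'\in L^{2}(\mu_1)$ and $f_2,f_2'\in L^{2}(\mu_2)$. Each has the form $t\mapsto\phi/(\omega-t)-1$, with $\phi\neq0$ and $\Im\omega>0$. The first statement gives $\|f_1\|\|f_2\|\leq1$ and $\|f_1'\|\|f_2'\|\leq1$ for their $L^{2}$ norms, whereas
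\[
\int f_1f_1'\,d\mu_1\int f_2f_2'\,d\mu_2=1.
\]
So equality holds in the Cauchy--Schwarz inequality for both integrals. Choose $j$ such that $\mu_j$ has three points in its support. Then $f_j(t)$ agrees at these points with a nonzero multiple of $\overline{f_j'(t)}$. Both are M\"{o}bius functions of the real variable $t$, so they coincide. This is impossible, since their poles lie in opposite half-planes.

Finally, \eqref{eq:system} gives $\Delta(z,w)(\omega_1(z)-\omega_1(w))=(1+k_B(z,w))(z-w)$, which yields the third statement.
\end{proof}

In particular, $\omega_1$ and $G$ extend continuously to $I$, and \eqref{eq:thermal} defines a state $\langle\,\cdot\,\rangle_E$ for every $E\in I$. The next lemma converts an observable into a matrix of trace zero.

\begin{lem}\label{lem:center}
Given an $N\times N$ matrix $M$ and $z,w\in\Omega$, there is a number $m$ such that
\[
M_0=\left(\overline{\omega_1(z)}-A\right)^{-1}(M-m)\left(\omega_1(w)-A\right)^{-1}
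\]
has trace zero. We have $\|M_0\|\leq C\|M\|$, $\|M_0\|_2\leq C\|M\|_2$, and
\[
|m-\langle M\rangle_E|\leq C\left(|z-E|+|w-E|\right)\|M\|,\qquad E\in I.
\]
\end{lem}

\begin{proof}
The coefficient of $-m$ in $\tr M_0$ is
\[
G_{\nu_A}\left(\overline{\omega_1(z)},\omega_1(w)\right)=\frac{\overline{G(z)}-G(w)}{\omega_1(w)-\overline{\omega_1(z)}}.
\]
Its modulus is at least $c$, because $-\Im G\geq c$ on $\Omega$. So $m$ exists, and $|m|$ is at most $C\min(\|M\|,N^{-1/2}\|M\|_2)$. The bounds for $M_0$ follow. By Proposition \ref{prop:delta}, $m$ is a Lipschitz function of $(z,w)$ with constant $C\|M\|$, and it equals $\langle M\rangle_E$ at $z=w=E$.
\end{proof}

\section{unitary integrals and an entropy inequality}

The matrices $A$ and $B$ do not appear in this section, and all constants in it are absolute. We use only the following properties.

\begin{defn}
A pair $(\alpha,\beta)$ of normal $N\times N$ matrices is \emph{admissible} if
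\[
\tr\alpha=\tr\beta=0,\qquad \tr\alpha^{*}\alpha\leq1,\qquad\tr\beta^{*}\beta\leq1.
\]
\end{defn}

\subsection{Two integrals over the unitary group}

Moments of determinants over the unitary group are commonly computed by duality; see, for instance, \cite{FK}. We need only a polynomial upper bound. The estimate for the isotypic components in its proof is of the kind used in \cite{KW}.

\begin{lem}\label{lem:det}
If $(\alpha,\beta)$ is admissible, then $\E|\det(1-U\beta U^{*}\alpha)|^{2}\leq(N+1)^{6}$.
\end{lem}

\begin{proof}
We may assume that $\alpha$ and $\beta$ are diagonal. Put $v_p=(1,\overline{\alpha_{pp}})$ and $w_p=(1,-\beta_{pp})$ in $\C^{2}$, and consider the vectors
\[
\Psi_v=\bigwedge_{p=1}^{N}e_p\otimes v_p,\qquad\Psi_w=\bigwedge_{p=1}^{N}e_p\otimes w_p
\]
in $\wedge^{N}(\C^{N}\otimes\C^{2})$. Then $\langle\Psi_v,\wedge^{N}(U\otimes1)\Psi_w\rangle=\det(U-\alpha U\beta)$, which has the same modulus as the determinant in question.

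Skew Howe duality \cite{Ho} gives the orthogonal decomposition
\[
\wedge^{N}(\C^{N}\otimes\C^{2})=\bigoplus_{0\leq q\leq N/2}\mathcal{A}_q\otimes\mathcal{B}_q.
\]
Here $\mathcal{A}_q$ is the irreducible representation of $U(N)$ whose diagram has two columns, of lengths $N-q$ and $q$, and $\mathcal{B}_q$ is the irreducible representation of $GL_2$ with highest weight $(N-q,q)$. We have $\dim\mathcal{B}_q\leq N+1$, and the dual Jacobi--Trudi formula gives
\[
\dim\mathcal{A}_q=\binom{N}{q}^{2}-\binom{N}{q-1}^{2}\geq\frac{1}{N+1}\binom{N}{q}^{2}.
\]
Let $\Psi_{v,q}$ and $\Psi_{w,q}$ be the components of our two vectors. By the Schur orthogonality relations,
\begin{equation}\label{eq:schur}
\E|\det(U-\alpha U\beta)|^{2}\leq\sum_q\frac{\|\Psi_{v,q}\|^{2}\|\Psi_{w,q}\|^{2}}{\dim\mathcal{A}_q}.
\end{equation}

Admissibility implies that $N^{-1}\sum_pv_pv_p^{*}\leq1$. So for every positive semidefinite $2\times2$ matrix $P$ of trace one, the inequality of arithmetic and geometric means gives
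\[
\langle\Psi_v,\wedge^{N}(1\otimes P)\Psi_v\rangle=\prod_p\langle v_p,Pv_p\rangle\leq1.
\]
Take $P=g\diag(1-s,s)g^{*}$ with $s=q/N$, and average over $g\in U(2)$. The averaged operator is a nonnegative scalar on each summand. On the $q$-th summand this scalar is a normalized character, so it is at least $(1-s)^{N-q}s^{q}/(N+1)$. Since $\binom{N}{q}(1-s)^{N-q}s^{q}\geq1/(N+1)$, we obtain
\[
\|\Psi_{v,q}\|^{2}\leq(N+1)^{2}\binom{N}{q}.
\]
The same bound holds for $\Psi_{w,q}$. Hence each term in \eqref{eq:schur} is at most $(N+1)^{5}$.
\end{proof}

The second integral measures how likely $U$ is to carry one frame close to another.

\begin{lem}\label{lem:kernel}
There is a set $\mathcal{S}$ of at most $N^{C}$ positive definite $4\times4$ matrices with the following property. Let $1\leq\sigma\leq N^{3}$, and let $X,Y$ be $N\times4$ matrices with $\|X\|_2^{2}+\|Y\|_2^{2}\leq N\sigma$. Then some $S\in\mathcal{S}$ satisfies $\|S\|\leq2\sigma$, $X^{*}X\leq NS$, $Y^{*}Y\leq NS$, and
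\[
\E\,e^{-\|X-UY\|_2^{2}}\leq N^{C}e^{-4N}(\det S)^{-N}.
\]
\end{lem}

\begin{proof}
Write $X=O_X|X|$ and $Y=O_Y|Y|$, where $O_X$ and $O_Y$ are $N\times4$ isometries. The matrix $Z=O_X^{*}UO_Y$ is distributed as a corner of $U$. Its density on the $4\times4$ contractions is proportional to $\det(1-Z^{*}Z)^{n}$, where $n=N-8$ \cite{Co}. Integrating over $\|Z\|\leq N^{-1/2}$ shows that the normalizing factor is at most $CN^{16}$. Put
\[
Q=\begin{pmatrix}1&-Z\\-Z^{*}&1\end{pmatrix},\qquad
\mathcal{V}=\begin{pmatrix}X_0\\Y_0\end{pmatrix},\qquad
\begin{aligned}X_0&=(X^{*}X+N^{-4})^{1/2},\\ Y_0&=(Y^{*}Y+N^{-4})^{1/2}.\end{aligned}
\]
Then $\det Q=\det(1-Z^{*}Z)$. Moreover, $\Tr\mathcal{V}^{*}Q\mathcal{V}$ differs from $\|X-UY\|_2^{2}$ by at most $C$, because the two are equal when $X_0,Y_0$ are replaced by $|X|,|Y|$. Applying the inequality $e^{-s}\leq(n/e)^{n}s^{-n}$ to the eigenvalues of $\mathcal{V}^{*}Q\mathcal{V}$, we get
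\begin{equation}\label{eq:sup}
\E\,e^{-\|X-UY\|_2^{2}}\leq CN^{16}\left(\frac{n}{e}\right)^{4n}\sup_{\|Z\|<1}\left(\frac{\det Q}{\det\mathcal{V}^{*}Q\mathcal{V}}\right)^{n}.
\end{equation}

Diagonalize $X_0^{2}$ and $Y_0^{2}$ simultaneously by congruence. This gives an invertible $W$ such that $X_0W^{-1}$ has orthogonal columns $x_1,\dots,x_4$ and $Y_0W^{-1}$ has orthogonal columns $y_1,\dots,y_4$. We normalize $W$ so that $\max(\|x_j\|,\|y_j\|)=1$ for every $j$. The matrix $T=W^{*}W$ then satisfies
\[
X_0^{2}\leq T,\qquad Y_0^{2}\leq T,\qquad T\leq X_0^{2}+Y_0^{2}.
\]
We claim that
\begin{equation}\label{eq:claim}
\det\mathcal{V}^{*}Q\mathcal{V}\geq\det T\,\det Q.
\end{equation}
Let $\mathcal{V}_1=\mathcal{V}W^{-1}$. Let $\mathcal{W}$ be the $8\times4$ isometry whose $j$-th column is $(x_j,0)$ if $\|x_j\|=1$, and $(0,y_j)$ otherwise. Then $\mathcal{W}^{*}\mathcal{V}_1=1$, so the Cauchy--Schwarz inequality gives $\mathcal{V}_1^{*}Q\mathcal{V}_1\geq(\mathcal{W}^{*}Q^{-1}\mathcal{W})^{-1}$. Complete $\mathcal{W}$ to a unitary $(\mathcal{W},\mathcal{W}')$ in which every column lies in one of the two summands of $\C^{4}\oplus\C^{4}$. The positive matrix $\mathcal{W}'^{*}Q\mathcal{W}'$ has ones on its diagonal. By Jacobi's formula for complementary minors and Hadamard's inequality,
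\[
\det\mathcal{W}^{*}Q^{-1}\mathcal{W}=\frac{\det\mathcal{W}'^{*}Q\mathcal{W}'}{\det Q}\leq\frac{1}{\det Q}.
\]
This proves \eqref{eq:claim}. Since $\det T\leq N^{C}$ and $(n/e)^{n}\leq(N/e)^{N}$, the right side of \eqref{eq:sup} is at most $N^{C}e^{-4N}\det(T/N)^{-N}$.

Now let $\mathcal{S}$ consist of the positive definite matrices of norm at most $2N^{3}$ with entries in $N^{-7}\mathbb{Z}[i]$. Choose $S\in\mathcal{S}$ with $T/N\leq S\leq T/N+N^{-6}$. As $T\geq N^{-4}$, we have $S\leq(1+1/N)T/N$. Thus $(\det S)^{N}\leq e^{4}\det(T/N)^{N}$, and $S$ has the required properties.
\end{proof}

\subsection{The entropy inequality}

Fix two admissible pairs $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$, which may be equal, and put
\begin{equation}\label{eq:theta}
\theta=\min_{k,l\in\{1,2\}}\left|\tr(\alpha_k^{*}\alpha_k)\tr(\beta_k^{*}\beta_k)-\tr(\alpha_k\alpha_l)\tr(\beta_k\beta_l)\right|\leq2.
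\end{equation}
The operators $\bal=\diag(\alpha_1,\alpha_2)$ and $\bbe=\diag(\beta_1,\beta_2)$ act on $\C^{2}\otimes\C^{N}$. We identify a $2\times2$ matrix $R$ with $R\otimes1$, and we write $\tau=N^{-1}\Tr$ for operators on this space. Define two positive maps with values in the $4\times4$ matrices by
\[
\Phi(\Sigma)=(\mathrm{id}\otimes\tr)\begin{pmatrix}\Sigma&\Sigma\bal^{*}\\\bal\Sigma&\bal\Sigma\bal^{*}\end{pmatrix},\qquad
\Phi'(\Sigma)=(\mathrm{id}\otimes\tr)\begin{pmatrix}\bbe\Sigma\bbe^{*}&\bbe\Sigma\\\Sigma\bbe^{*}&\Sigma\end{pmatrix}.
\]
Admissibility gives $\Phi(1)\leq1$ and $\Phi'(1)\leq1$.

The first assertion of the next lemma is a form of the operator Jensen inequality \cite{Ch} for the logarithm. We keep its remainder in resolvent form, as is done for the data processing inequality in \cite{CV}. The point here is that $\theta$ controls the case of near equality.

\begin{lem}\label{lem:entropy}
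Let $\Sigma,\Sigma'$ be positive definite operators on $\C^{2}\otimes\C^{N}$, and let $S$ be a positive definite $4\times4$ matrix with $\Phi(\Sigma)\leq S$ and $\Phi'(\Sigma')\leq S$. Then
\[
\delta=\log\det S-\frac{1}{N}\log\det\Sigma-\frac{1}{N}\log\det\Sigma'\geq0.
\]
If $\theta>0$, then every $N\times N$ matrix $M_0$ of trace zero satisfies
\begin{equation}\label{eq:stable}
\left|\Tr\Sigma(e_{12}\otimes M_0)\right|\leq C_0\|S\|\left(\frac{\sqrt{N\delta}}{\theta}\|M_0\|_2+\frac{N\delta}{\theta^{2}}\|M_0\|\right),
\end{equation}
where $e_{12}$ is a matrix unit and $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Multiplying $\Sigma$, $\Sigma'$ and $S$ by a common scalar does not change $\delta$, so we assume $\|S\|=1$. For $t>0$, split $R=(S+t)^{-1}$ into $2\times2$ blocks $R_{11},R_{12},R_{21},R_{22}$, and put
\[
J=R_{11}+\bal^{*}R_{21},\qquad J'=R_{22}+\bbe^{*}R_{12}.
\]
Since each $\alpha_l$ has trace zero, $\tau(J)=\Tr R_{11}$. Since $\Phi(\Sigma+t)\leq S+t$,
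\[
\tau(J^{*}(\Sigma+t)J)=\Tr\left(R\,\Phi(\Sigma+t)R\right)_{11}\leq\Tr R_{11}.
\]
Write $\|X\|_\tau^{2}=\tau(X^{*}X)$. Expanding the square, we obtain
\begin{equation}\label{eq:rem}
\begin{aligned}
\varepsilon(t):=\tau((\Sigma+t)^{-1})-\Tr R_{11}&\geq\left\|(\Sigma+t)^{1/2}\left((\Sigma+t)^{-1}-J\right)\right\|_\tau^{2}\\
&\geq t\left\|(\Sigma+t)^{-1}-J\right\|_\tau^{2}.
\end{aligned}
\end{equation}
In the same way, $\varepsilon'(t):=\tau((\Sigma'+t)^{-1})-\Tr R_{22}$ is at least $t\|(\Sigma'+t)^{-1}-J'\|_\tau^{2}$. The integral of $\varepsilon+\varepsilon'$ over $(0,\infty)$ equals $\delta$. This proves that $\delta\geq0$.

From now on, fix $t\in[1,2]$ with $\varepsilon(t)+\varepsilon'(t)\leq\delta$. We first show that $R_{21}$ is small. By \eqref{eq:rem} and its analogue, $J$ and $J'$ lie within $\sqrt{\delta}$ of Hermitian operators. So $J-J^{*}$ and $J'-J'^{*}$ have $\tau$-norm at most $2\sqrt{\delta}$. Fix $k,l\in\{1,2\}$, and let $u=(R_{21})_{kl}$ and $v=(R_{12})_{kl}$. The $(k,l)$ blocks of these two operators are
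\[
u\,\alpha_k^{*}-v\,\alpha_l\qquad\text{and}\qquad v\,\beta_k^{*}-u\,\beta_l.
\]
Multiply them by $\alpha_k$ and $\beta_k$, respectively, and take normalized traces. This gives
\[
\begin{cases}
|u\tr(\alpha_k^{*}\alpha_k)-v\tr(\alpha_k\alpha_l)|\leq2\sqrt{\delta};\\
|v\tr(\beta_k^{*}\beta_k)-u\tr(\beta_k\beta_l)|\leq2\sqrt{\delta}.
\end{cases}
\]
All four coefficients have modulus at most one. Eliminating $v$, we get $\theta|u|\leq4\sqrt{\delta}$. Therefore
\begin{equation}\label{eq:R21}
\|R_{21}\|_2^{2}\leq64\,\delta/\theta^{2}.
\end{equation}

Next let $T=S_{11}+t$, so that $1\leq T\leq3$. The Schur complement formula gives $R_{11}=T^{-1}+R_{12}R_{22}^{-1}R_{21}$, and we have $R_{22}\geq1/3$. By \eqref{eq:R21} and the choice of $t$,
\begin{equation}\label{eq:second}
\tau((\Sigma+t)^{-1})-\Tr T^{-1}\leq C\delta/\theta^{2}.
\end{equation}
Put $K=\Sigma-S_{11}$. Two applications of the resolvent identity yield
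\[
(\Sigma+t)^{-1}-T^{-1}=-T^{-1}KT^{-1}+T^{-1}K(\Sigma+t)^{-1}KT^{-1}.
\]
The first term on the right has nonnegative trace, because $(\mathrm{id}\otimes\tr)\Sigma=\Phi(\Sigma)_{11}\leq S_{11}$. For the second term we use $T\leq3$ and $0<\Sigma+t\leq K+3$. If $d_j$ are the eigenvalues of $K$, then \eqref{eq:second} gives
\[
\sum_j\frac{d_j^{2}}{3+d_j}\leq CN\delta/\theta^{2}.
\]
Separating the eigenvalues $d_j\leq3$ from the others, we write $K=K_1+K_2$, where $\|K_1\|_2^{2}$ and the trace norm of $K_2$ are both at most $CN\delta/\theta^{2}$. Finally, $\Tr S_{11}(e_{12}\otimes M_0)=0$, since $M_0$ has trace zero. So $\Sigma$ may be replaced by $K_1+K_2$ in \eqref{eq:stable}, and the estimate follows.
\end{proof}

We now combine the last two lemmas. For $\xi=(\xi_1,\xi_2)$ and $\zeta=(\zeta_1,\zeta_2)$ in $\C^{2}\otimes\C^{N}$, form the $N\times4$ matrices
\begin{equation}\label{eq:frames}
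X=(\xi_1,\ \xi_2,\ \alpha_1\xi_1,\ \alpha_2\xi_2),\qquad Y=(\beta_1\zeta_1,\ \beta_2\zeta_2,\ \zeta_1,\ \zeta_2).
\end{equation}
For a Borel set $\mathcal{E}\subset\C^{4N}$, define
\[
\mathcal{Z}(\mathcal{E})=\pi^{-4N}\int_{\mathcal{E}}\E\,e^{-\|X-UY\|_2^{2}}\,d\xi\,d\zeta.
\]
Let $\mathcal{E}_\sigma$ be the set on which $\|X\|_2^{2}+\|Y\|_2^{2}\leq N\sigma$.

\begin{prop}\label{prop:volume}
\emph{(Volume estimate)} Let $1\leq\sigma\leq N^{3}$.
\begin{enumerate}[$\qquad(1)$]
\item We have $\mathcal{Z}(\mathcal{E}_\sigma)\leq N^{C}$.
\item Suppose that $\theta>0$, $\delta>0$ and $\tr M_0=0$. Let $\mathcal{E}$ be the subset of $\mathcal{E}_\sigma$ on which
\begin{equation}\label{eq:bad}
\Re\langle\xi_1,M_0\xi_2\rangle>2C_0\sigma\left(\frac{\sqrt{N\delta}}{\theta}\|M_0\|_2+\frac{N\delta}{\theta^{2}}\|M_0\|\right).
\end{equation}
Then $\mathcal{Z}(\mathcal{E})\leq N^{C}e^{-N\delta}$.
\end{enumerate}
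\end{prop}

\begin{proof}
For $S\in\mathcal{S}$ with $\|S\|\leq2\sigma$, consider the bounded sets
\[
\mathcal{X}_S=\{\xi:X^{*}X\leq NS\},\qquad\mathcal{Y}_S=\{\zeta:Y^{*}Y\leq NS\}.
\]
In case (2) we add the condition \eqref{eq:bad} to the definition of $\mathcal{X}_S$. By Lemma \ref{lem:kernel}, the quantity to be estimated is at most
\begin{equation}\label{eq:sum}
N^{C}\sum_S(\pi e)^{-4N}(\det S)^{-N}\vol(\mathcal{X}_S)\vol(\mathcal{Y}_S).
\end{equation}
Consider a term in which both volumes are positive. Let $\Sigma$ be the average of $\xi\xi^{*}$ over $\mathcal{X}_S$, and let $\Sigma'$ be the average of $\zeta\zeta^{*}$ over $\mathcal{Y}_S$. Both are positive definite. Jensen's inequality gives
\[
1\geq\int_{\mathcal{X}_S}\frac{e^{-\langle\xi,\Sigma^{-1}\xi\rangle}}{\pi^{2N}\det\Sigma}\,d\xi\geq\frac{\vol(\mathcal{X}_S)}{(\pi e)^{2N}\det\Sigma},
\]
and similarly for $\mathcal{Y}_S$.

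The matrices $N\Phi(\xi\xi^{*})$ and $N\Phi'(\zeta\zeta^{*})$ are the transposes of $X^{*}X$ and $Y^{*}Y$. So Lemma \ref{lem:entropy} applies to $\Sigma$, $\Sigma'$ and the transpose of $S$. Let $\delta_S$ be the number it provides. Our term in \eqref{eq:sum} is then at most $e^{-N\delta_S}$, and $\delta_S\geq0$. In case (2), $\Tr\Sigma(e_{12}\otimes M_0)$ is the average of $\langle\xi_1,M_0\xi_2\rangle$ over $\mathcal{X}_S$. Comparing \eqref{eq:bad} with \eqref{eq:stable}, we see that $\delta_S>\delta$. Since the sum has at most $N^{C}$ terms, both statements follow.
\end{proof}

\section{eigenstate thermalization}

We return to the matrix \eqref{eq:model}. Let $P_{E,\eta}$ be the spectral projection of $H$ for the interval $[E-\eta,E+\eta]$. Its range is an \emph{energy shell}. Since every eigenvector lies in arbitrarily thin shells, the hypothesis \eqref{eq:eth} is part of the following question.

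\begin{problem}\label{prob}
How close is the compression $P_{E,\eta}MP_{E',\eta}$ of a deterministic observable to $\langle M\rangle_EP_{E,\eta}P_{E',\eta}$, when the shells are allowed to be microscopic?
\end{problem}

To connect this with Section 3, put, for $z\in\Omega$,
\[
\alpha(z)=\left(\frac{\Im\omega_1(z)}{\Im\omega_2(z)}\right)^{1/2}a(z),\qquad
\beta(z)=\left(\frac{\Im\omega_2(z)}{\Im\omega_1(z)}\right)^{1/2}b(z).
\]
By \eqref{eq:norms} this pair is admissible, and by \eqref{eq:bulk} it is bounded in norm. Take two points $z_l=E_l+i\eta\in\Omega$, and let $\alpha_l=\alpha(z_l)$ and $\beta_l=\beta(z_l)$. The constant \eqref{eq:theta} becomes
\[
\theta=\min_{k,l}\left|\Delta(z_k,z_l)-\Delta(z_k,\overline{z_k})\right|.
\]
By Proposition \ref{prop:delta}, there is a constant $\eta_0\in(0,1/2]$ such that
\begin{equation}\label{eq:thetabound}
\theta\geq c\qquad\text{whenever }\eta\leq\eta_0.
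\end{equation}

Next, consider the operator
\[
\Lambda(z)=\begin{pmatrix}1&-U\beta(z)\\\alpha(z)&-U\end{pmatrix}
\]
on $\C^{N}\oplus\C^{N}$. We have $|\det\Lambda(z)|=|D(z)|$. The solution of $\Lambda(z)(x,y)=(g,g')$ is
\[
x=(1-U\beta U^{*}\alpha)^{-1}(g-U\beta U^{*}g'),\qquad y=U^{*}(\alpha x-g').
\]
So \eqref{eq:factor} gives
\begin{equation}\label{eq:inverse}
\|\Lambda(z)^{-1}\|_2^{2}\leq C\|(z-H)^{-1}\|_2^{2}+CN.
\end{equation}
In the notation \eqref{eq:frames}, we have $\|X-UY\|_2^{2}=\sum_l\|\Lambda(z_l)(\xi_l,\zeta_l)\|^{2}$. Hence, for each fixed $U$,
\begin{equation}\label{eq:gamma}
d\gamma_U=\pi^{-4N}|D(z_1)D(z_2)|^{2}\,e^{-\|X-UY\|_2^{2}}\,d\xi\,d\zeta
\end{equation}
is a probability measure. It is the law of the pair of vectors $\Lambda(z_l)^{-1}g_l$, where $g_1,g_2$ are independent standard complex Gaussian vectors in $\C^{2N}$.

\begin{lem}\label{lem:apriori}
For every $L\geq1$ there is a constant $K$ with the following property. If $z=E+i\eta\in\Omega$ and $\log N/N\leq\eta\leq1/2$, then with probability at least $1-e^{-LN\eta}$ we have
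\[
|D(z)|^{2}\leq e^{KN\eta}\qquad\text{and}\qquad\|\Lambda(z)^{-1}\|_2^{2}\leq KN/\eta.
\]
\end{lem}

\begin{proof}
Take $z_1=z_2=z$. By \eqref{eq:inverse}, the $\gamma_U$-mean of $\|X\|_2^{2}+\|Y\|_2^{2}$ is at most $CN/\eta^{2}\leq N^{4}/2$. So $\gamma_U(\mathcal{E}_{N^{3}})\geq1/2$ for every $U$. Divide by $|D(z)|^{4}$ and take expectations. Proposition \ref{prop:volume} (1) gives
\[
\E|D(z)|^{-4}\leq2\mathcal{Z}(\mathcal{E}_{N^{3}})\leq N^{C}.
\]
Lemma \ref{lem:det} bounds $\E|D(z)|^{2}$ and $\E|D(z+i\eta)|^{2}$ by $N^{C}$ as well. Now $N\leq e^{N\eta}$. By Markov's inequality, outside an event of probability $e^{-LN\eta}$, the three numbers $|D(z)|^{2}$, $|D(z)|^{-2}$ and $|D(z+i\eta)|^{2}$ are at most $e^{(L+C)N\eta}$. The result follows from \eqref{eq:density} and \eqref{eq:inverse}.
\end{proof}

We can now answer Problem \ref{prob} in the bulk.

\begin{thm}\label{thm:main}
\emph{(Thermalization of energy shells)} Let $A$, $B$ and $I$ satisfy the assumptions of Section 2.1. For every $L\geq1$ there are constants $C_L$ and $N_L$ such that the following holds for all $N\geq N_L$, all $\eta\geq\log N/N$, and all deterministic $N\times N$ matrices $M$. With probability at least $1-e^{-LN\eta}$,
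\[
\left\|P_{E,\eta}\left(M-\langle M\rangle_E\right)P_{E',\eta}\right\|\leq C_L\left(\sqrt{\frac{\eta}{N}}\,\|M\|_2+\eta\|M\|\right)
\]
simultaneously for all $E,E'\in I$.
\end{thm}

\begin{proof}
The left side is at most $2\|M\|$, so we may assume that $\eta\leq\eta_0$. We first fix $E_1,E_2\in I$, and put $z_l=E_l+i\eta$ and $P_l=P_{E_l,2\eta}$. Let $m$ and $M_0$ be given by Lemma \ref{lem:center} for $z=z_1$ and $w=z_2$. Apply Lemma \ref{lem:apriori} with $L+3$ in place of $L$, and let $\mathcal{G}$ be the event that its conclusions hold at both points $z_l$. Put
\[
\sigma=K_1/\eta,\qquad\delta=K_2\eta,\qquad
t=2C_0K_1\left(\frac{1}{\theta}\sqrt{\frac{\delta}{N}}\,\|M_0\|_2+\frac{\delta}{\theta^{2}}\|M_0\|\right),
\]
where the large constants $K_1$ and $K_2$, depending on $L$, will be chosen below. We have $1\leq\sigma\leq N^{3}$ for large $N$. Let $\mathcal{E}$ be the deterministic set in Proposition \ref{prop:volume} (2). The right side of \eqref{eq:bad} is then $Nt/\eta$. We shall estimate the probability of the event
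\[
\mathcal{B}=\mathcal{G}\cap\left\{\|P_1(M-m)P_2\|>t\right\}.
\]

Fix $U\in\mathcal{B}$, and choose unit vectors $\psi_l$ in the range of $P_l$ with $\langle\psi_1,(M-m)\psi_2\rangle>t$. Define $h_l=(\xi_l^{0},\zeta_l^{0})$ by
\[
\xi_l^{0}=\sqrt{N/\eta}\;(\omega_1(z_l)-A)\psi_l,\qquad\zeta_l^{0}=U^{*}\alpha_l\xi_l^{0}.
\]
Since $\|(z_l-H)\psi_l\|\leq3\eta$, the factorization \eqref{eq:factor} gives
\begin{equation}\label{eq:signal}
\|h_l\|^{2}\leq CN/\eta,\qquad\|\Lambda(z_l)h_l\|^{2}\leq CN\eta,\qquad\langle\xi_1^{0},M_0\xi_2^{0}\rangle>Nt/\eta.
\end{equation}

Let $(n_1,n_2)$ have the law $\gamma_U$, and let $\gamma_U'$ be the law of $(h_1+n_1,h_2+n_2)$. Because $U\in\mathcal{G}$, we have $\|n_1\|^{2}+\|n_2\|^{2}\leq4KN/\eta$ with probability at least $1/2$. We choose $K_1$ so large that, on this event, all four points $(h_1\pm n_1,h_2\pm n_2)$ lie in $\mathcal{E}_\sigma$. The average of $\Re\langle\xi_1,M_0\xi_2\rangle$ over these four points is $\langle\xi_1^{0},M_0\xi_2^{0}\rangle$. So at least one of them lies in $\mathcal{E}$. Both $\gamma_U$ and the event just used are invariant under the changes of sign, whence $\gamma_U'(\mathcal{E})\geq1/8$.

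Shifting a standard complex Gaussian vector by $v$ produces a density whose second moment is $e^{2\|v\|^{2}}$. By the Cauchy--Schwarz inequality and \eqref{eq:signal},
\[
\frac{1}{64}\leq\gamma_U'(\mathcal{E})^{2}\leq\gamma_U(\mathcal{E})\exp\left(2\sum_l\|\Lambda(z_l)h_l\|^{2}\right)\leq\gamma_U(\mathcal{E})\,e^{CN\eta}.
\]
This holds for every $U\in\mathcal{B}$. We integrate over $\mathcal{B}$, using \eqref{eq:gamma}, the bound for $|D(z_l)|$ on $\mathcal{G}$, and Proposition \ref{prop:volume} (2). The result is
\[
\mathbb{P}(\mathcal{B})\leq64\,e^{(C+2K)N\eta}\,\mathcal{Z}(\mathcal{E})\leq64\,N^{C}e^{(C+2K-K_2)N\eta}.
\]
As $N\leq e^{N\eta}$, we can choose $K_2$ so that $\mathbb{P}(\mathcal{B})\leq e^{-(L+3)N\eta}$. By \eqref{eq:thetabound} and Lemma \ref{lem:center}, we conclude that
\begin{equation}\label{eq:fixed}
\|P_1(M-m)P_2\|\leq t\leq C_L\left(\sqrt{\eta/N}\,\|M\|_2+\eta\|M\|\right)
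\end{equation}
outside an event of probability at most $3e^{-(L+3)N\eta}$.

It remains to let the energies vary. Choose an $\eta$-net in $I$ with at most $N$ points. With probability at least $1-e^{-LN\eta}$, the bound \eqref{eq:fixed} holds for all pairs $E_1,E_2$ in this net. Given $E,E'\in I$, take net points within distance $\eta$ of them, so that $P_{E,\eta}\leq P_1$ and $P_{E',\eta}\leq P_2$. If $|E-E'|>2\eta$, then $P_{E,\eta}P_{E',\eta}=0$, and $m$ can be replaced by any number. Otherwise Lemma \ref{lem:center} gives $|m-\langle M\rangle_E|\leq C\eta\|M\|$. In both cases the theorem follows from \eqref{eq:fixed}.
\end{proof}

The shells are invariant under $e^{isH}$. So Theorem \ref{thm:main} implies that every state in a bulk shell gives a bounded observable its thermal value at all times, up to an error of order $\sqrt{\eta}$. On the smallest scale we obtain the hypothesis \eqref{eq:eth}.

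\begin{cor}\label{cor:eth}
\emph{(Eigenstate thermalization)} Let $L\geq1$, let $M$ be a deterministic matrix, and let $v$ be a deterministic unit vector. For $N\geq N_L$, each of the following statements holds with probability at least $1-N^{-L}$. They hold simultaneously for all orthonormal eigenbases of $H$ and all indices with $\lambda_i,\lambda_j\in I$.
\begin{enumerate}[$\qquad(1)$]
\item We have
\[
\left|\langle u_i,Mu_j\rangle-\delta_{ij}\langle M\rangle_{\lambda_i}\right|\leq C_L\,\frac{\sqrt{\log N}\,\|M\|_2+\log N\,\|M\|}{N}.
\]
In particular, the error is at most $2C_L\|M\|\sqrt{\log N/N}$.
\item We have $|\langle v,u_i\rangle|^{2}\leq C_L\log N/N$.
\item The energy of $u_i$ is divided between the two summands according to
\[
\left|\langle u_i,Au_i\rangle-\frac{\Im\left(\omega_1(\lambda_i)G(\lambda_i)\right)}{\Im G(\lambda_i)}\right|\leq C_L\sqrt{\frac{\log N}{N}}.
\]
\end{enumerate}
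\end{cor}

\begin{proof}
Statement (1) is Theorem \ref{thm:main} with $\eta=\log N/N$, $E=\lambda_i$ and $E'=\lambda_j$. For (2), take $M=vv^{*}$ and note that $\langle vv^{*}\rangle_E\leq C/N$ by \eqref{eq:bulk}. For (3), take $M=A$ and evaluate \eqref{eq:thermal} by taking imaginary parts in $\tr(\omega_1-A)^{-1}=G$ and $\tr A(\omega_1-A)^{-1}=\omega_1G-1$.
\end{proof}

Statement (3) says that the denoising formula of Bun, Allez, Bouchaud and Potters \cite{BABP} is valid for each single bulk eigenvector. It is also the analogue for free sums of the equipartition principle in \cite{BES21}. Since $U^{*}HU=B+U^{*}AU$, all of our results hold for the observables $UMU^{*}$ as well, with $B$ and $\omega_2$ in place of $A$ and $\omega_1$.

We close with two examples on the sharpness of these results.

\begin{example}
(The error term) Let $N$ be divisible by four, let $A$ be a projection of rank $N/2$, and let $I$ have nonempty interior. With probability tending to one, $H$ has an eigenvalue in $I$. Choose a unit eigenvector $u$ for the smallest such eigenvalue, uniformly at random. By Corollary \ref{cor:eth} and \eqref{eq:bulk}, we have $\|Au\|^{2}\geq c$ with probability tending to one. The law of $H$ is invariant under the unitaries commuting with $A$. So the direction of $Au$ is uniformly distributed in the range of $A$, independently of its length.

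Now let $M=AMA$ be Hermitian with trace zero, so that $\langle M\rangle_E=0$. Then $\langle u,Mu\rangle$ is $\|Au\|^{2}$ times a quadratic form in a uniform unit vector, and its tails are given by beta distributions in the following two cases. If $M^{2}=A$, it exceeds $c\sqrt{L\log N/N}$ with probability greater than $N^{-L}$, for large $N$. If $M$ has rank two and norm one, it exceeds $cL\log N/N$ with such a probability. Hence neither term in Corollary \ref{cor:eth} (1) can be reduced in order.
\end{example}

\begin{example}
(Zeros of the denominator) Let $A^{2}=B^{2}=1$ and $\tr A=\tr B=0$, so that both laws are supported on two points. Their free convolution is the arcsine law, whose bulk is $(-2,2)$. Here $F(z)=\sqrt{z^{2}-4}$ and $\omega_1=\omega_2=(z+F)/2$. For $0<|E|<2$, the boundary values from above satisfy $F(E)=F(-E)$. This gives $k_A(E,-E)=k_B(E,-E)=-1$, and therefore $\Delta(E,-E)=0$.

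Thermalization fails at these same pairs of energies. Let $u$ be a unit eigenvector with eigenvalue $E$. The identity $\|(E-A)u\|=\|UBU^{*}u\|=1$ gives $\langle u,Au\rangle=E/2$. Since $A-UBU^{*}$ anticommutes with $H$, the normalization $u'$ of the vector $(A-UBU^{*})u=(2A-E)u$ is an eigenvector with eigenvalue $-E$. Then
\[
|\langle u',Au\rangle|^{2}=1-E^{2}/4,
\]
which does not tend to zero. So the assumption that one limit law has three points in its support, which we needed for Proposition \ref{prop:delta}, cannot be dropped.
\end{example}

Finally, our results are confined to the bulk and to the unitary group. At a spectral edge the bound \eqref{eq:thetabound} degenerates, and Lemma \ref{lem:det} has been proved only for complex Haar matrices. We have also not determined the limiting distribution of the fluctuations in \eqref{eq:eth}.

\begin{thebibliography}{99}

\bibitem{BS} \'{A}. Backhausz and B. Szegedy, On the almost eigenvectors of random regular graphs, \textit{Ann. Probab.} \textbf{47} (2019), 1677--1725.

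\bibitem{BES16} Z. Bao, L. Erd\H{o}s, and K. Schnelli, Local stability of the free additive convolution, \textit{J. Funct. Anal.} \textbf{271} (2016), 672--719.

\bibitem{BES17} ---------, Local law of addition of random matrices on optimal scale, \textit{Comm. Math. Phys.} \textbf{349} (2017), 947--990.

\bibitem{BES21} ---------, Equipartition principle for Wigner matrices, \textit{Forum Math. Sigma} \textbf{9} (2021), e44.

\bibitem{BB} S. T. Belinschi and H. Bercovici, A new approach to subordination results in free probability, \textit{J. Anal. Math.} \textbf{101} (2007), 357--365.

\bibitem{BBGS} S. T. Belinschi, H. Bercovici, Y. Gu, and P. Skoufranis, Analytic subordination for bi-free convolution, \textit{J. Funct. Anal.} \textbf{275} (2018), 926--966, arXiv:1702.01673.

\bibitem{BL} L. Benigni and P. Lopatto, Optimal delocalization for generalized Wigner matrices, \textit{Adv. Math.} \textbf{396} (2022), 108109.

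\bibitem{Bi} P. Biane, Processes with free increments, \textit{Math. Z.} \textbf{227} (1998), 143--174.

\bibitem{BY} P. Bourgade and H.-T. Yau, The eigenvector moment flow and local quantum unique ergodicity, \textit{Comm. Math. Phys.} \textbf{350} (2017), 231--278.

\bibitem{BABP} J. Bun, R. Allez, J.-P. Bouchaud, and M. Potters, Rotational invariant estimator for general noisy matrices, \textit{IEEE Trans. Inform. Theory} \textbf{62} (2016), 7475--7490.

\bibitem{CV} E. A. Carlen and A. Vershynina, Recovery map stability for the data processing inequality, \textit{J. Phys. A} \textbf{53} (2020), 035204.

\bibitem{CL} Z. Che and B. Landon, Local spectral statistics of the addition of random matrices, \textit{Probab. Theory Related Fields} \textbf{175} (2019), 579--654.

\bibitem{Ch} M.-D. Choi, A Schwarz inequality for positive linear maps on $C^{*}$-algebras, \textit{Illinois J. Math.} \textbf{18} (1974), 565--574.

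\bibitem{CEHK} G. Cipolloni, L. Erd\H{o}s, J. Henheik, and O. Kolupaiev, Gaussian fluctuations for the equipartition principle for Wigner matrices, \textit{Forum Math. Sigma} \textbf{11} (2023), e74.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, and D. Schr\"{o}der, Eigenstate thermalization hypothesis for Wigner matrices, \textit{Comm. Math. Phys.} \textbf{388} (2021), 1005--1048.

\bibitem{CES2} ---------, Rank-uniform local law for Wigner matrices, \textit{Forum Math. Sigma} \textbf{10} (2022), e96.

\bibitem{Co} B. Collins, Product of random projections, Jacobi ensembles and universality problems arising from free probability, \textit{Probab. Theory Related Fields} \textbf{133} (2005), 315--344.

\bibitem{De} J. M. Deutsch, Quantum statistical mechanics in a closed system, \textit{Phys. Rev. A} \textbf{43} (1991), 2046--2049.

\bibitem{ER} L. Erd\H{o}s and V. Riabov, Eigenstate thermalization hypothesis for Wigner-type matrices, \textit{Comm. Math. Phys.} \textbf{405} (2024), 282.

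\bibitem{FK} Y. V. Fyodorov and B. A. Khoruzhenko, On absolute moments of characteristic polynomials of a certain class of complex random matrices, \textit{Comm. Math. Phys.} \textbf{273} (2007), 561--599.

\bibitem{Ho} R. Howe, Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond, \textit{Israel Math. Conf. Proc.} \textbf{8} (1995), 1--182.

\bibitem{HW} H.-W. Huang and J.-C. Wang, Analytic aspects of the bi-free partial $R$-transform, \textit{J. Funct. Anal.} \textbf{271} (2016), 922--957.

\bibitem{Ka} V. Kargin, Subordination for the sum of two random matrices, \textit{Ann. Probab.} \textbf{43} (2015), 2119--2150.

\bibitem{KW} M. Keyl and R. F. Werner, Estimating the spectrum of a density operator, \textit{Phys. Rev. A} \textbf{64} (2001), 052311.

\bibitem{Le} F. Lehner, On the computation of spectra in free probability, \textit{J. Funct. Anal.} \textbf{183} (2001), 451--471.

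\bibitem{Sr} M. Srednicki, Chaos and quantum thermalization, \textit{Phys. Rev. E} \textbf{50} (1994), 888--901.

\bibitem{V} D. V. Voiculescu, Free probability for pairs of faces II: 2-variables bi-free partial $R$-transform and systems with rank $\leq1$ commutation, \textit{Ann. Inst. Henri Poincar\'{e} Probab. Stat.} \textbf{52} (2016), 1--15.

\end{thebibliography}

\end{document}
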